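\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\st}{\mathrm{st}}

\begin{document}

\title{Littlewood--Richardson coefficients for Jack polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The structure constants of the Jack polynomials deform the Littlewood--Richardson numbers. Stanley conjectured in 1989 that, suitably normalized, they are polynomials in the parameter $\alpha$ with non-negative coefficients. We prove that they take non-negative values, for all partitions with at most $N$ rows, whenever $\alpha\geq\max\{N,\binom{N-1}{2}+1\}$. It follows that the highest and the lowest coefficient of every non-zero Stanley polynomial are positive. The proof rests on a new Littlewood--Richardson rule. This expresses a structure constant as a sum of positive real integrals, weighted by Poincar\'e polynomials of projective varieties evaluated on the unit circle.
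\end{abstract}

\maketitle

\section{A Littlewood--Richardson rule for Jack polynomials}

The Jack polynomials $P_\lambda$ are the limit of the Macdonald polynomials as $t\to1$ with $q=t^\alpha$. Their structure constants are defined by:
$$ P_\mu(X)P_\nu(X)=\sum_\lambda f^\lambda_{\mu\nu}(\alpha)P_\lambda(X). $$
At $\alpha=1$ these are the Littlewood--Richardson numbers $c^\lambda_{\mu\nu}$. Langer's thesis \cite{LANGER} studies bases of the ring of symmetric functions which share the numbers $c^\lambda_{\mu\nu}$. It then proves Kawanaka's identity by means of the Pieri formulae for Macdonald polynomials. Those formulae describe multiplication by a single row or column. We are concerned here with the product of two arbitrary Jack polynomials.

In terms of the integral forms $J_\lambda$, put:
$$ g^\lambda_{\mu\nu}(\alpha)=\langle J_\mu J_\nu,J_\lambda\rangle_\alpha . $$
This is $f^\lambda_{\mu\nu}$ times a product of hook lengths which is positive for $\alpha>0$. It is a polynomial in $\alpha$ by a theorem of Knop and Sahi \cite{KS}. Stanley conjectured that its coefficients are non-negative integers \cite[Conjecture 8.3]{STANLEY}. The weaker assertion that $f^\lambda_{\mu\nu}(\alpha)\geq0$ for all $\alpha>0$ is also open. It is the Jack case of a conjecture of Gorin and Marcus \cite[Section 2]{GM}.

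The published positivity results which cover all triples of partitions concern the three values $\alpha=1/2,1,2$. There the Jack polynomials are spherical functions (see \cite[Chapter VII]{MAC} and \cite{GM}). The analogous statement for Hall--Littlewood polynomials is also known \cite{SCHWER}. For general $\alpha$ there are the Pieri formulae, product formulae for some triples with $c^\lambda_{\mu\nu}=1$ \cite{NAQVI}, and an alcove walk formula whose terms have both signs \cite{YIP}. For recent work on the conjecture see \cite{MICKLER}.

Our main result gives an interval of positivity which depends only on the number of rows, and not on their lengths. For $N\geq2$ let:
$$ \alpha_N=\max\Bigl\{N,\binom{N-1}{2}+1\Bigr\}, $$
so that $\alpha_N=2,3,4,7,11,\dots$ for $N=2,3,4,5,6,\dots$.

\begin{theorem}\label{main}
Suppose that $f^\lambda_{\mu\nu}$ is not identically zero, as is the case when $c^\lambda_{\mu\nu}>0$.
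\begin{enumerate}
\item If $\lambda$ has at most $N$ rows, then $f^\lambda_{\mu\nu}(\alpha)>0$ for all $\alpha>\alpha_N$.
\item If $\lambda$ has at most $N$ columns, then $f^\lambda_{\mu\nu}(\alpha)>0$ for all $0<\alpha<1/\alpha_N$.
\end{enumerate}
\end{theorem}

By continuity, all structure constants of the Jack polynomials in $N$ variables are non-negative for $\alpha\geq\alpha_N$. Letting $\alpha$ tend to infinity and to zero, we obtain a part of Stanley's conjecture with no restriction on the partitions.

\begin{corollary}
If $g^\lambda_{\mu\nu}\neq0$, then its highest and its lowest non-zero coefficients are positive.
\end{corollary}

We do not prove the whole conjecture. Our method says nothing about the other coefficients, or about the values of $\alpha$ between the two intervals.

Theorem \ref{main} comes from an exact formula, Theorem \ref{rule}. We write $f^\lambda_{\mu\nu}$ as an integral over a torus, and then move the contour onto the real axis. The phases acquired on the way add up to the Poincar\'e polynomial of a smooth projective variety. The hard Lefschetz theorem then determines their sign.

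In section \ref{jack} we recall what is needed about Jack polynomials. Section \ref{quiver} contains the torus integral, and in section \ref{flags} we state the rule. The proofs of both theorems occupy section \ref{proof}, which ends with an example.

\subsection{Jack polynomials}\label{jack}

The main reference for this section is Macdonald \cite[Chapter VI, Section 10]{MAC}. Throughout we put $\theta=1/\alpha>0$. We write $\mathbb T$ for the unit circle, and integrals over $\mathbb T^k$ are with respect to normalized Haar measure.

In $k$ variables we have $P_{\kappa+(1^k)}=x_1\cdots x_kP_\kappa$. This defines $P_\kappa$ for every weakly decreasing sequence of $k$ integers. We then have (see \cite[Section 2]{GM}):
$$ P_\kappa(x_1^{-1},\dots,x_k^{-1})=P_{\kappa^*}(x_1,\dots,x_k),\qquad \kappa^*=(-\kappa_k,\dots,-\kappa_1). $$
The orthogonality relations and the Cauchy identity read:
\begin{gather}
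\int_{\mathbb T^k}P_\kappa\overline{P_\rho}\,\Delta_k=\delta_{\kappa\rho}\,h^{(k)}_\kappa,\qquad \Delta_k(x)=\prod_{i\neq j}(1-x_i/x_j)^\theta,\label{orth}\\
\prod_{i,j}(1-x_iy_j)^{-\theta}=\sum_\kappa b_\kappa P_\kappa(x)P_\kappa(y).\label{cauchy}
\end{gather}
The constants $h^{(k)}_\kappa$ and $b_\kappa$ are positive and explicitly known.

There is an automorphism of the ring of symmetric functions which sends $P_\lambda^{(\alpha)}$ to a positive multiple of $P_{\lambda'}^{(1/\alpha)}$. Hence $f^\lambda_{\mu\nu}(\alpha)$ and $f^{\lambda'}_{\mu'\nu'}(1/\alpha)$ have the same sign, and the second part of Theorem \ref{main} follows from the first.

From now on $\lambda,\mu,\nu$ have at most $N$ rows and $|\lambda|=|\mu|+|\nu|$. For $\lambda$ with at most $N$ rows, the coefficient vanishes unless these conditions hold.

\subsection{A constant term}\label{quiver}

\subsubsection{The quiver}
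We use the star-shaped quiver which appears in the work of Derksen and Weyman on $c^\lambda_{\mu\nu}$ \cite{DW}. It has three legs:
$$ (j,1)\to(j,2)\to\cdots\to(j,N),\qquad j=1,2,3, $$
and the three nodes $(j,N)$ are identified to form the \emph{centre}. The node $i=(j,k)$ has dimension $d_i=k$.

Let $V$ be a set with $d_i$ elements at each node $i$, and let $n=|V|$. For distinct $u,v\in V$ put:
$$ A_{uv}=\begin{cases}1&\text{if there is an arrow from the node of $u$ to the node of $v$,}\\-1&\text{if $u$ and $v$ are at the same node,}\\0&\text{otherwise.}\end{cases} $$
For $S\subseteq V$ we write $\bar S$ for the complement, and we put:
$$ A(S,\bar S)=\sum_{u\in S,\,v\in\bar S}A_{uv}. $$
We call $S$ \emph{proper} if it is neither empty nor $V$. For a vector $\sigma\in\mathbb R^V$ we write $\sigma(S)=\sum_{u\in S}\sigma_u$.

The following is a case of a well-known computation of Kac \cite{KAC}.

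\begin{lemma}\label{kac}
If $S$ is proper, then $A(S,\bar S)+A(\bar S,S)\geq1$.
\end{lemma}
\begin{proof}
Let $S$ contain $s_id_i$ of the elements at the node $i$. The integer in question is:
\begin{multline*}
\sum_{i\to j}d_id_j(s_i+s_j-2s_is_j)-2\sum_id_i^2s_i(1-s_i)\\
=\sum_{i\to j}d_id_j(s_i-s_j)^2+\sum_id_is_i(1-s_i)\Bigl(\sum_{j\sim i}d_j-2d_i\Bigr),
\end{multline*}
where $j\sim i$ means that the nodes are adjacent. The last bracket is $N-3$ at the centre and zero elsewhere.

The first sum on the right is positive. Otherwise all the $s_i$ would agree, and a node of dimension one would force them to be $0$ or $1$. This settles $N\geq3$. For $N=2$ the second sum is negative only if $s_i=1/2$ at the centre, and then the total is $3/2-1/2$.
\end{proof}

\subsubsection{The integrand}
Let $a^1=\mu$, $a^2=\nu$ and $a^3=\lambda^*$, regarded as sequences of length $N$. Define:
$$ \sigma_u=\begin{cases}a^j_k-a^j_{k+1}&\text{if $u$ is at $(j,k)$ with $k<N$,}\\a^1_N+a^2_N+a^3_N&\text{if $u$ is at the centre.}\end{cases} $$
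Then $\sigma(V)=|\mu|+|\nu|-|\lambda|=0$. Using principal branches, let:
$$ F(z)=\prod_uz_u^{\sigma_u}\prod_{u\neq v}(1-z_v/z_u)^{-\theta A_{uv}}. $$
This function is homogeneous of degree zero. It is holomorphic wherever no ratio $z_v/z_u$ is a positive real number.

Its growth is governed by the vector $\tau\in\mathbb R^V$ given by:
\begin{equation}\label{tau}
\tau(S)=\sigma(S)+\frac\theta2\bigl(A(S,\bar S)-A(\bar S,S)\bigr).
\end{equation}
Thus $\tau_u=\sigma_u+\frac\theta2\sum_v(A_{uv}-A_{vu})$ and $\tau(V)=0$. We regard $x\in\mathbb R^V$ as defined modulo constant vectors, and put $\|x\|=\max_ux_u-\min_ux_u$.

\begin{lemma}\label{bound}
Let $0<\theta<1/N$. Then $F$ is integrable on $\mathbb T^V$. Moreover there is a function $G$ on $\mathbb R^V/\mathbb R$ such that $G(x)e^{\theta\|x\|/4}$ is integrable and:
$$ |F(e^{x+iy})|\leq e^{\tau\cdot x}G(x)\qquad\text{for all }y. $$
\end{lemma}
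\begin{proof}
If $\operatorname{Re}\zeta=r$, then $|1-e^\zeta|\,e^{-(r+|r|)/2}$ lies between $1-e^{-|r|}$ and $2$. Therefore:
\begin{gather*}
|F(e^{x+iy})|\leq C\exp\Bigl(\tau\cdot x-\frac\theta2\sum_{u\neq v}A_{uv}|x_u-x_v|\Bigr)G_0(x),\\
G_0(x)=\prod_{A_{uv}=1}\bigl(1-e^{-|x_u-x_v|}\bigr)^{-\theta}.
\end{gather*}
Putting $S_t=\{u:x_u>t\}$, Lemma \ref{kac} gives:
$$ \sum_{u\neq v}A_{uv}|x_u-x_v|=\int_{\mathbb R}\bigl(A(S_t,\bar S_t)+A(\bar S_t,S_t)\bigr)dt\geq\|x\|. $$
So we may take $G=Ce^{-\theta\|x\|/2}G_0$, provided that the integrals of $G_0$ over unit cubes are uniformly bounded.

To see that they are, fix one central coordinate and integrate along the legs, beginning at the outer ends. When its turn comes, a variable $x_u$ occurs in at most $N$ factors. Since $N\theta<1$, H\"older's inequality bounds the integral over $x_u$ by a constant. The same argument applies on the torus.
\end{proof}

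The next proposition uses the standard contour integral for Jack polynomials \cite{AMOS}. For $k<N$ let $\kappa(j,k)$ be the partition $(a^j_1-a^j_{k+1},\dots,a^j_k-a^j_{k+1})$. Define the positive constant:
$$ K=h^{(N)}_\lambda\prod_{j=1}^3\prod_{k=1}^{N-1}b_{\kappa(j,k)}\,h^{(k)}_{\kappa(j,k)}. $$

\begin{proposition}\label{ct}
For $0<\theta<1/N$ we have $\displaystyle Kf^\lambda_{\mu\nu}=\int_{\mathbb T^V}F$.
\end{proposition}
\begin{proof}
Let $\kappa$ have at most $k$ parts. By \eqref{orth} and \eqref{cauchy}, for $|x_1|,\dots,|x_{k+1}|<1$:
$$ \int_{\mathbb T^k}P_\kappa(y)\prod_{i,l}(1-x_i/y_l)^{-\theta}\,\Delta_k(y)=b_\kappa h^{(k)}_\kappa P_\kappa(x_1,\dots,x_{k+1}). $$
We have $|1-rz|\geq|1-z|/2$ for $z\in\mathbb T$ and $0\leq r\leq1$. So the identity extends to $x\in\mathbb T^{k+1}$ by dominated convergence.

Now integrate $F$ along the $j$th leg, as Lemma \ref{bound} permits. The function at the first node is $P_{\kappa(j,1)}$. At the node $(j,k+1)$, the monomial in $F$ turns $P_{\kappa(j,k)}$ into $P_{\kappa(j,k+1)}$. At the centre it turns $P_{\kappa(j,N-1)}$ into $P_{a^j}$. Apart from the constants $b_\kappa h^{(k)}_\kappa$, there remains:
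\[ \int_{\mathbb T^N}P_\mu P_\nu\overline{P_\lambda}\,\Delta_N=h^{(N)}_\lambda f^\lambda_{\mu\nu}.\qedhere \]
\end{proof}

\subsection{Stable flags}\label{flags}

For moduli of quiver representations see King \cite{KING} and Reineke \cite{REINEKE}.

\subsubsection{Stability}
Fix a vector $\eta_0\in\mathbb R^V$ which is constant on each node, with $\eta_0(V)=0$ and $\eta_0(S)\neq0$ for all proper $S$. It exists because the dimension vector $d$ has an entry equal to one.

Put $\eta=\tau+\epsilon\eta_0$, where $\epsilon>0$ is so small that:
\begin{itemize}
\item $\eta(S)$ has the sign of $\tau(S)$ whenever $\tau(S)\neq0$;
\item $|\epsilon\eta_0\cdot x|\leq\theta\|x\|/4$ for all $x$.
\end{itemize}
Then $\eta(S)\neq0$ for all proper $S$.

Let $E=\bigoplus_iE_i$ be the vector space with basis $V$, graded by the nodes. Let $R$ be the space of representations of the quiver on $E$, and let $\mathcal G=\prod_iGL(E_i)$. For a graded subspace $L$ put $\eta(L)=\sum_i\eta_i\dim L_i$. A representation is \emph{stable} if $\eta(L)<0$ for every subrepresentation other than $0$ and $E$. Only the signs of the numbers $\eta(S)$ matter here.

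The quiver has no cycles, and every semistable representation is stable. So by \cite{KING} the quotient $\mathcal M=R^{\st}/\mathcal G$ of the complex stable locus is a smooth projective variety, possibly empty. The quotient map is a principal bundle for $\mathcal G/\mathbb G_m$, and:
$$ \dim\mathcal M=\dim R-\dim\mathcal G+1=\binom{N-1}{2}. $$
Since some $d_i$ equals one, the spaces $E_i$ descend to vector bundles on $\mathcal M$.

\subsubsection{Flags}
Let $w=(w_1,\dots,w_n)$ be an ordering of $V$. We write $v<_wu$ if $v$ comes before $u$, and we put $S_k(w)=\{w_1,\dots,w_k\}$.

The spans of the sets $S_k(w)$ form a flag in $E$. Let $R_w\subseteq R$ be the linear space of representations which preserve this flag. Let $B\subseteq\mathcal G$ be the Borel subgroup which preserves it, and let $U$ be the unipotent radical of $B$. Define:
$$ X_w=R^{\st}_w/B\ \subseteq\ R^{\st}/B. $$
Thus $X_w$ parametrizes stable representations together with a composition series of type $w$.

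The variety $R^{\st}/B$ is the fibre product of the complete flag bundles of the $E_i$ over $\mathcal M$. Hence it is a tower of projective bundles over $\mathcal M$, with fibres of dimension at most $N-1$.

The subvariety $X_w$ is closed. It is smooth because $R_w^{\st}$ is open in a vector space. If it is not empty, its dimension is:
\begin{equation}\label{dim}
\dim R_w-\dim U-(n-1)=A_w-n+1,\qquad A_w=\sum_{v<_wu}A_{uv}.
\end{equation}

\subsubsection{The rule}
Put $\omega=e^{i\pi\theta}$. For a smooth projective variety $X$ define:
$$ [X]=\sum_j\dim H^j(X,\mathbb C)\,\omega^{\dim X-j}. $$
For example $[\mathbb P^{m-1}]$ is the quantum integer $[m]=\sin(m\pi\theta)/\sin(\pi\theta)$.

For an ordering $w$, with $S_k=S_k(w)$, define:
\begin{gather*}
m_k(w)=-\sigma(S_k)+\theta A(\bar S_k,S_k),\\
I_w=\int_{(0,1)^{n-1}}\prod_{k=1}^{n-1}t_k^{m_k(w)-1}\prod_{j<l}(1-t_jt_{j+1}\cdots t_{l-1})^{-\theta(A_{w_jw_l}+A_{w_lw_j})}\,dt.
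\end{gather*}
The substitution $t_k=\exp(x_{w_{k+1}}-x_{w_k})$ shows that $I_w$ is the integral of $|F(e^x)|$ over the chamber:
$$ W_w=\{x_{w_1}>x_{w_2}>\cdots>x_{w_n}\}\subseteq\mathbb R^V/\mathbb R. $$
If $X_w$ is not empty, then $\eta(S_k)<0$ for all $k<n$, so $\eta\cdot x\leq0$ on $W_w$. In that case Lemma \ref{bound} gives $0<I_w<\infty$ for $\theta<1/N$.

\begin{theorem}\label{rule}
For $0<\theta<1/N$ we have:
$$ Kf^\lambda_{\mu\nu}=\Bigl(\frac{\sin\pi\theta}{\pi}\Bigr)^{n-1}\sum_w[X_w]\,I_w, $$
where the sum is over the orderings $w$ of $V$ for which $X_w$ is not empty.
\end{theorem}

\section{The proof}\label{proof}

Steps one and two below prove Theorem \ref{rule}, and step three deduces Theorem \ref{main}. We begin with a simple case and with a lemma on contours.

\subsection{The case of two variables}

Consider a quiver with two nodes of dimension one, joined by $m$ arrows. The torus integral is then the coefficient of $z^s$ in $(1-z)^{-m\theta}$. For $m\theta<1$ we may wrap the circle around the cut $[1,\infty)$.

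The two sides of the cut carry the phases $\omega^{m}$ and $\omega^{-m}$. Their difference is $(\omega-\omega^{-1})[m]$, so:
$$ \frac{(m\theta)_s}{s!}=\frac{\sin\pi\theta}{\pi}\,[\mathbb P^{m-1}]\int_0^1t^{s+m\theta-1}(1-t)^{-m\theta}\,dt. $$
Here $\mathbb P^{m-1}$ is the moduli space of stable representations.

For integrals of Selberg type in several variables, such phases are known to be described by quantum groups \cite{SV}. We need to find them explicitly for the torus.

\subsection{A lemma on contours}

The following lemma extends Brion's formula for a simplex \cite{BRION} from exponentials to holomorphic functions. Let:
$$ \mathcal T=\Bigl\{\xi\in\mathbb C^n:\ \sum_k\xi_k=2\pi i,\ \operatorname{Im}\xi_k>0\text{ for all }k\Bigr\}. $$
For $0<\delta<2\pi/n$, let $\Sigma_\delta\subseteq\mathcal T$ be the simplex on which $\operatorname{Re}\xi=0$ and all $\operatorname{Im}\xi_k\geq\delta$. Its vertex $\xi^{(m)}$ has $\xi_k=i\delta$ for $k\neq m$.

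Given distinct real numbers $c_1,\dots,c_n$, define the cones:
$$ C_m=\Bigl\{r\in\mathbb R^n:\ \sum_kr_k=0,\ (c_m-c_k)r_k>0\text{ for }k\neq m\Bigr\}. $$
On $\Sigma_\delta$ and $C_m$ we use Lebesgue measure in any $n-1$ of the coordinates.

\begin{lemma}\label{contour}
Let $F$ be holomorphic on $\mathcal T$. Suppose that $|F(\xi)|\leq e^{c\cdot r}g(r)$, where $r=\operatorname{Re}\xi$ and $g$ is integrable. Then:
$$ i^{n-1}\int_{\Sigma_\delta}F=\sum_{m=1}^n\ \prod_{k\neq m}\sgn(c_m-c_k)\int_{C_m}F(\xi^{(m)}+r)\,dr. $$
\end{lemma}
\begin{proof}
First let $F=e^{a\cdot\xi}$ with $\operatorname{Re}a=c$. Although this function does not satisfy the bound, both sides converge, and both are equal to:
$$ \sum_m\frac{e^{a\cdot\xi^{(m)}}}{\prod_{k\neq m}(a_m-a_k)}. $$
On the left this is the Hermite--Genocchi formula for a divided difference. On the right each integral is a product of $n-1$ elementary ones.

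In general put $H=Fe^{-c\cdot\xi}$, and use $\xi_1,\dots,\xi_{n-1}$ as coordinates. By Cauchy's theorem, the Fourier transform:
$$ \hat H(\kappa)=(2\pi)^{1-n}\int H(r+is)e^{-i\kappa\cdot(r+is)}\,dr $$
does not depend on $s\in\operatorname{Im}\mathcal T$. Hence $|\hat H(\kappa)|\leq Ce^{\kappa\cdot s}$ for every such $s$.

The set $\operatorname{Im}\mathcal T$ is open. So $\hat H(\kappa)e^{-\kappa\cdot s}$ decays exponentially in $\kappa$, uniformly for $s\in\operatorname{Im}\Sigma_\delta$. Fourier inversion gives:
$$ F(\xi)=\int\hat H(\kappa)e^{(c+i\kappa)\cdot\xi}\,d\kappa. $$
Since $e^{c\cdot r}$ is integrable on each $C_m$, the result follows from the first case by Fubini's theorem.
\end{proof}

\subsection{Step one}

Let $0<\theta<1/N$. In this step we move the integral of Proposition \ref{ct} onto the real chambers. For orderings $w$ and $p$ of $V$, define:
\begin{gather*}
\varepsilon(p)=\prod_{k=1}^{n-1}\sgn\eta(S_k(p)),\qquad A_{w,p}=\sum_{v<_wu,\ v<_pu}A_{uv},\\
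\operatorname{Pos}(p)=\{k<n:\eta(S_k(p))>0\},\\
\operatorname{Des}_w(p)=\{k<n:p_{k+1}<_wp_k\}.
\end{gather*}
Let $\Pi(w)$ be the set of $p$ with $\operatorname{Des}_w(p)=\operatorname{Pos}(p)$, and put:
$$ \Psi_w(Q)=\sum_{p\in\Pi(w)}\varepsilon(p)\,Q^{A_{w,p}}. $$

\begin{proposition}\label{rotate}
We have:
$$ (2\pi i)^{n-1}\int_{\mathbb T^V}F=\sum_w\omega^{A_w}\Psi_w(\omega^{-2})\,I_w. $$
The sum is over the $w$ with $\Pi(w)\neq\emptyset$, and for these $I_w$ is finite.
\end{proposition}
\begin{proof}
Up to a set of measure zero, $\mathbb T^V/\mathbb T$ is the disjoint union of $(n-1)!$ simplices. There is one for each cyclic order of the points $z_u$ on the circle.

Represent a cyclic order by an ordering $p$, and put $p_{n+1}=p_1$. For $\xi\in\mathcal T$ let $z_{p_{k+1}}/z_{p_k}=e^{\xi_k}$. The simplex is then the part of $\mathcal T$ where $\operatorname{Re}\xi=0$. The $z_u$ have distinct arguments throughout $\mathcal T$, so $F$ is holomorphic there.

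Write $x_u=\log|z_u|$ and $c_k=-\eta(S_k(p))$. The $c_k$ are distinct, and $\eta\cdot x=c\cdot\operatorname{Re}\xi$. By Lemma \ref{bound} and the choice of $\eta$, we may apply Lemma \ref{contour} with $g=Ge^{\theta\|x\|/4}$.

To the vertex $\xi^{(m)}$ we attach the cyclic rotation of $p$ which ends with $p_m$. Then $c_m-c_k$ is the value of $\eta$ on the initial segment of that rotation which ends with $p_k$. As the simplex and the vertex vary, each ordering of $V$ occurs exactly once.

Now let $\delta\to0$. Dominated convergence applies on the simplices because $F$ is integrable on the torus. It applies on the cones because $\eta\cdot x\leq0$ there. We obtain:
$$ (2\pi i)^{n-1}\int_{\mathbb T^V}F=\sum_p\varepsilon(p)\int_{C_p}F_p(x)\,dx. $$
Here $C_p$ is the cone on which $(x_{p_{k+1}}-x_{p_k})\,\eta(S_k(p))>0$ for all $k<n$. The function $F_p(x)$ is the limit of $F(e^{x+iy})$ as $y\to0$ with $y_{p_1}<\cdots<y_{p_n}$.

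Up to measure zero, $C_p$ is the union of the chambers $W_w$ for which $p\in\Pi(w)$. On $W_w$ the factor $1-z_v/z_u$ is negative exactly when $v<_wu$. Its argument then tends to $-\pi$ if $u<_pv$, and to $\pi$ if $v<_pu$. Therefore:
$$ F_p(x)=\omega^{A_w-2A_{w,p}}\,|F(e^x)|\qquad\text{on }W_w. $$
Summing over $p$ for each $w$ completes the proof.
\end{proof}

\subsection{Step two}

We now show that $\Psi_w$ counts the points of $X_w$. The argument adapts Reineke's solution of the Harder--Narasimhan recursion \cite{REINEKE} to representations with a flag. A similar signed sum over orderings occurs in the Coulomb branch formula of Manschot, Pioline and Sen \cite{MPS}.

\begin{lemma}\label{chains}
Let $M$ be a representation on $E$ over a finite field. Consider the sum $\sum(-1)^r$ over all chains $L_1\subsetneq\cdots\subsetneq L_r$ of subrepresentations with every $\eta(L_j)>0$, including the empty chain. This sum is $1$ if $M$ is stable over the algebraic closure, and $0$ otherwise.
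\end{lemma}
\begin{proof}
If $M$ is stable there is only the empty chain. Suppose that it is not. For subrepresentations $L$ and $L'$ we have:
$$ \eta(L)+\eta(L')=\eta(L\cap L')+\eta(L+L'). $$
So over the algebraic closure there is a largest subrepresentation $L_0$ among those which maximize $\eta$. Being unique, it is defined over the finite field. Also $\eta(L_0)>0$.

The displayed identity gives $\eta(L\cap L_0)\geq\eta(L)$. Thus the order-preserving map $L\mapsto L\cap L_0$ sends the poset of subrepresentations with $\eta>0$ to itself. Since $L\supseteq L\cap L_0\subseteq L_0$, this poset is contractible. Our sum is minus its reduced Euler characteristic, which is zero.
\end{proof}

\begin{proposition}\label{count}
For every prime power $Q$ we have:
$$ \frac{|R_w^{\st}(\mathbb F_Q)|}{|U(\mathbb F_Q)|}=(-1)^{n-1}\Psi_w(Q). $$
\end{proposition}
\begin{proof}
Sum Lemma \ref{chains} over $M\in R_w(\mathbb F_Q)$, and count the representations belonging to each chain of graded subspaces. By the Bruhat decomposition, every such chain lies in the $U$-orbit of exactly one chain of coordinate subspaces. The latter is given by proper subsets $T_1\subsetneq\cdots\subsetneq T_r$ of $V$, with all $\eta(T_j)>0$.

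Put $T_{r+1}=V$, and let $\ell(u)$ be the least $j$ with $u\in T_j$. Consider the pairs $(u,v)$ with $v<_wu$ and $\ell(v)\leq\ell(u)$.
\begin{itemize}
\item Those with $A_{uv}=1$ are coordinates on the space of representations in $R_w$ which preserve the chain.
\item Those with $A_{uv}=-1$ are coordinates on the stabilizer of the chain in $U$.
\end{itemize}
After division by $|U(\mathbb F_Q)|$, the orbit therefore contributes $(-1)^rQ^a$, where $a$ is the sum of $A_{uv}$ over these pairs.

Let $p$ be the ordering which lists $T_1$, then $T_2\setminus T_1$, and so on, each in the order $w$. For $v<_wu$, the conditions $\ell(v)\leq\ell(u)$ and $v<_pu$ are equivalent. Hence $a=A_{w,p}$.

The chains which lead to a given $p$ correspond to the sets $J=\{|T_1|,\dots,|T_r|\}$ such that:
$$ \operatorname{Des}_w(p)\subseteq J\subseteq\operatorname{Pos}(p). $$
The sum of $(-1)^{|J|}$ over these sets vanishes unless $p\in\Pi(w)$. In that case it equals $(-1)^{|\operatorname{Pos}(p)|}=(-1)^{n-1}\varepsilon(p)$.
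\end{proof}

\begin{proof}[Proof of Theorem \ref{rule}]
The stable locus is defined over $\mathbb Z$, since its complement is a finite union of images of projective incidence varieties. Spread out the principal bundle $R_w^{\st}\to X_w$ over a finitely generated subring of $\mathbb C$.

Its group $B/\mathbb G_m$ is connected and has $(Q-1)^{n-1}|U(\mathbb F_Q)|$ points. By Lang's theorem and Proposition \ref{count}, over every finite field to which the subring maps:
$$ |X_w(\mathbb F_Q)|=N_w(Q):=\frac{\Psi_w(Q)}{(1-Q)^{n-1}}. $$
The rational function $N_w$ is an integer at infinitely many integers, so it is a polynomial. In particular $\Psi_w=0$ if $X_w$ is empty.

A theorem of Katz \cite{KATZ} states that a complex variety with such a counting polynomial has Hodge--Deligne polynomial $N_w(xy)$. As $X_w$ is smooth and projective, this gives:
$$ \sum_j\dim H^j(X_w,\mathbb C)\,z^j=N_w(z^2). $$
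Using \eqref{dim}, we find:
\begin{align*}
\omega^{A_w}\Psi_w(\omega^{-2})&=(\omega-\omega^{-1})^{n-1}\,\omega^{A_w-n+1}N_w(\omega^{-2})\\
&=(2i\sin\pi\theta)^{n-1}[X_w].
\end{align*}
The theorem now follows from Propositions \ref{ct} and \ref{rotate}.
\end{proof}

\subsection{Step three}

It remains to find the sign of $[X_w]$. We use the decomposition theorem, as in Lusztig's proof of positivity for canonical bases \cite{LUSZTIG}. Applying it separately to each stage of a tower keeps the quantum integers small.

We need the following combination of the decomposition theorem, the relative hard Lefschetz theorem and the bound on perverse amplitude \cite[6.2.5, 6.2.10, 4.2.4]{BBD}. Let $\rho$ be a projective morphism of complex varieties whose fibres have dimension at most $m$. Let $\mathcal K$ be a semisimple perverse sheaf of geometric origin on its source. Then:
\begin{equation}\label{bbd}
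R\rho_*\mathcal K\cong\bigoplus_{j=1}^{m+1}\ \bigoplus_{i=0}^{j-1}\mathcal K_j[j-1-2i],
\end{equation}
where the $\mathcal K_j$ are semisimple perverse sheaves of geometric origin. The brackets in \eqref{bbd} denote shifts.

\begin{proposition}\label{lefschetz}
If $X_w$ is not empty, then $[X_w]$ is a non-empty sum of products of quantum integers $[j]$ with $1\leq j\leq\alpha_N$. Hence $[X_w]>0$ for $0<\theta<1/\alpha_N$.
\end{proposition}
\begin{proof}
Regard $\omega$ as an indeterminate, and put $h(\mathcal K)=\sum_i\dim\mathbb H^i(\mathcal K)\,\omega^{-i}$. Taking hypercohomology in \eqref{bbd} gives:
$$ h(\mathcal K)=\sum_{j=1}^{m+1}[j]\,h(\mathcal K_j). $$
Start with the constant perverse sheaf on $X_w\subseteq R^{\st}/B$, for which $h(\mathcal K)=[X_w]$. Apply the formula successively to the maps in the tower:
$$ R^{\st}/B\to\cdots\to\mathcal M\to\text{point}. $$
The projective bundles have $m\leq N-1$, and the last map has $m=\binom{N-1}{2}$. On a point, $h$ is a non-negative integer. The resulting sum is not empty because $X_w$ has non-zero cohomology.

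Finally, $[j]>0$ whenever $0<j\theta<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<\theta<1/\alpha_N$. Every term in Theorem \ref{rule} is positive, so $f^\lambda_{\mu\nu}\geq0$. The quiver has no cycles, so every representation has a composition series with one-dimensional factors. Hence the inequality is strict exactly when a stable representation exists.

Call a proper set $S$ \emph{unavoidable} if every point of $R$ has a subrepresentation with the same dimension vector as the span of $S$. Having such a subrepresentation is a closed condition, and $R$ is irreducible. So a stable representation exists if and only if $\eta(S)<0$ for all unavoidable $S$.

Suppose that the rational function $f^\lambda_{\mu\nu}$ is not identically zero. Then stable representations exist for arbitrarily small $\theta$. For these $\theta$ every unavoidable $S$ has $\tau(S)\leq0$. Letting $\theta\to0$ in \eqref{tau}, we get $\sigma(S)\leq0$.

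Next we use a dimension count of Schofield \cite{SCHOFIELD}. The pairs consisting of a representation and a subrepresentation of the dimension vector of $S$ form a variety of dimension $\dim R-A(S,\bar S)$. If $S$ is unavoidable this variety maps onto $R$, so $A(S,\bar S)\leq0$. By Lemma \ref{kac} we then have $A(\bar S,S)>0$.

Equation \eqref{tau} now gives $\tau(S)<0$, and hence $\eta(S)<0$, for every $\theta>0$. So stable representations exist throughout the interval. This proves the first part, and the second part follows by the duality of section \ref{jack}.
\end{proof}

\subsection{The leading term}

The rule also gives a subtraction-free formula for the leading behaviour at $\alpha=\infty$, and hence for the highest coefficient of $g^\lambda_{\mu\nu}$. For small $\theta$ the signs of the $\eta(S)$ do not depend on $\theta$, and so neither do the varieties $X_w$. Sums over composition series of the following shape occur in the work of Baumann, Kamnitzer and Knutson \cite{BKK}.

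\begin{corollary}\label{leading}
If $f^\lambda_{\mu\nu}$ is not identically zero, then as $\theta\to0$:
$$ Kf^\lambda_{\mu\nu}\sim\theta^{n-1}\sum_{w:\,X_w\neq\emptyset}\frac{\chi(X_w)}{m_1(w)\cdots m_{n-1}(w)}. $$
All the Euler characteristics $\chi(X_w)$ and all the numbers $m_k(w)$ in this sum are positive.
\end{corollary}
\begin{proof}
We have $[X_w]\to\chi(X_w)$, and this is positive because $X_w$ has no odd cohomology. Since $\tau(S_k)\leq0$, Lemma \ref{kac} gives:
$$ m_k=-\tau(S_k)+\frac\theta2\bigl(A(S_k,\bar S_k)+A(\bar S_k,S_k)\bigr)>0. $$

Choose $C$ with all $m_k\leq C$ for small $\theta$, and substitute $t_k=s_k^{1/m_k}$. Then $m_1\cdots m_{n-1}I_w$ is the integral over the unit cube of the second product in $I_w$. Each base $1-t_j\cdots t_{l-1}$ lies between $1-s_j^{1/C}$ and $1$, and each exponent is $O(\theta)$. By dominated convergence this integral tends to $1$.
\end{proof}

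\subsection{An example}

Let $N=2$. The set $V$ consists of two central elements $c,c'$ and three outer elements $1,2,3$. Write $\ell_j=a^j_1-a^j_2$ and $s=(\ell_1+\ell_2+\ell_3)/2$, and suppose that every $\ell_j\leq s$. A stable representation is then a triple of vectors spanning distinct lines in a plane, and $\mathcal M$ is a point.

Up to exchanging $c$ and $c'$, the orderings with $X_w\neq\emptyset$ are as follows, where $(j,k,l)$ is any permutation of $(1,2,3)$:
$$ \begin{array}{c|c|c}
w&X_w&m_1,\ m_2,\ m_3,\ m_4\\ \hline
(c,c',j,k,l)&\mathbb P^1&s+2\theta,\ \ 2s+6\theta,\ \ \ell_k+\ell_l+4\theta,\ \ \ell_l+2\theta\\
(c,j,c',k,l)&\text{point}&s+2\theta,\ \ s-\ell_j+\theta,\ \ \ell_k+\ell_l+4\theta,\ \ \ell_l+2\theta
\end{array} $$
Adding the $24$ terms of Corollary \ref{leading}, we obtain:
$$ Kf^\lambda_{\mu\nu}\sim\frac{2\theta^4}{(s+2\theta)\prod_{j=1}^3(s-\ell_j+\theta)}. $$
This agrees with Dougall's classical formula for the integral of three Gegenbauer polynomials, which in our normalization reads:
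$$ Kf^\lambda_{\mu\nu}=\frac{\Gamma(1+2\theta)}{\Gamma(1+\theta)^2}\,\frac{\theta\,(2\theta)_s}{(\theta)_{s+1}}\prod_{j=1}^3\frac{(\theta)_{s-\ell_j}}{(s-\ell_j)!}. $$

\end{document}
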